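\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sX}{\mathsf{X}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bo}{\mathbf{o}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\al}{\alpha}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\val}{val}
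\DeclareMathOperator{\type}{type}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}{Problem}
\newtheorem{hyp}{Assumption}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\begin{document}

\title[The classification of Mather quotients]
{Large time profiles and the topological classification of Mather quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a convex, possibly degenerate, Hamilton--Jacobi--Bellman equation on the torus $\T^n$, the dependence of the large-time limit on the initial data is recorded by a function on a compact metric space, the generalized Mather quotient. We determine all the spaces that arise from smooth equations. For $n\ge2$, a nonempty compact metric space $Z$ is homeomorphic to such a quotient if and only if $2\dim Z+2\le n$. The necessity follows from a Sard-type theorem for degenerate viscous equations. For the sufficiency, we realize every admissible space by a first-order equation, using an infinitely renormalizable diffeomorphism. Thus, the same inequality classifies the quotient Aubry sets of smooth Tonelli Hamiltonians.
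\end{abstract}

\maketitle

\section{Introduction}

For large times, solutions of strictly convex Hamilton--Jacobi--Bellman equations on the torus settle on a stationary profile. This was proved in \cite{F,DS} for first-order equations and in \cite{CGMT} for degenerate viscous ones. Because the stationary problem can have many solutions, the profile retains some information about the initial data. Gomes, Mitake, and Tran \cite{GMT} expressed this dependence through generalized Mather measures. Their formula raises a structural question: how much information can survive in the limit? As we explain below, what survives is a function on a compact metric space attached to the equation. In Theorem \ref{thm:main}, we identify all the spaces that occur for smooth equations, in every dimension $n\ge2$.

We consider the following Cauchy problem.

\begin{problem}\label{P1}
Let $\T^n=\R^n/\Z^n$, with $n\ge2$. Given $a:\T^n\to[0,\infty)$, $H:\T^n\times\R^n\to\R$, and $u_0\in C(\T^n)$, find a viscosity solution of
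\[
u_t-a(x)\Delta u+H(x,Du)=0\quad\text{in }\T^n\times(0,\infty),\qquad u(\cdot,0)=u_0.
\]
\end{problem}

Our hypotheses are those of \cite{GMT}, with smooth coefficients.

\begin{hyp}\label{A1}
Both $a$ and $H$ are $C^\infty$.
\end{hyp}

\begin{hyp}\label{A2}
The matrix $D^2_{pp}H$ is positive definite at every point.
\end{hyp}

\begin{hyp}\label{A3}
For some $\beta>1$ and $C>0$,
\[
C^{-1}|p|^\beta-C\le H\le C(1+|p|^\beta),\quad
|D_xH|\le C(1+|p|^\beta),\quad |D_pH|\le C(1+|p|^{\beta-1}).
\]
\end{hyp}

Under these assumptions, there is a unique constant $c$ for which the following ergodic problem can be solved, and $u(\cdot,t)+ct$ converges uniformly to one of its solutions, $u_\infty$; see \cite{CGMT,LMT}.

\begin{problem}\label{P2}
Find a viscosity solution $v\in C(\T^n)$ of
\[
-a(x)\Delta v+H(x,Dv)=c\quad\text{in }\T^n.
\]
\end{problem}

We normalize $H$ so that $c=0$ and write $\cS$ for the set of solutions of Problem \ref{P2}. Thus, $\cS$ is the set of all large time profiles. Its elements have a common Lipschitz bound \cite[Theorem 3.1]{AT}.

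\subsection{Main results on the space of limiting profiles}

Let $L(x,q)=\sup_p(p\cdot q-H(x,p))$, and set $\cL\varphi=a\Delta\varphi-q\cdot D\varphi$. A probability measure $\mu$ on $\T^n\times\R^n$ with finite first moment is \emph{holonomic} if $\int\cL\varphi\,d\mu=0$ for every $\varphi\in C^2(\T^n)$. The minimum of $\int L\,d\mu$ over these measures is $0$ \cite{MT1}, and the minimizers are the \emph{generalized Mather measures}. Let $\cM_0$ be the closure of the union of the supports of their projections to $\T^n$. Two elements of $\cS$ that agree on $\cM_0$ are equal \cite{MT2}. The formula
\begin{equation}\label{delta}
\delta(x,y)=\sup_{v,w\in\cS}\big[(v-w)(x)-(v-w)(y)\big]
\end{equation}
defines a continuous semi-distance. The \emph{generalized Mather quotient}, $\cQ(a,H)$, is the compact metric space obtained from $(\cM_0,\delta)$ by identifying points at distance zero.

Fix $w\in\cS$. For every $u_0$, the difference $u_\infty-w$ descends to a function on $\cQ(a,H)$, and that function determines $u_\infty$. As $u_0$ varies, these functions separate the points of $\cQ(a,H)$. If $a>0$ everywhere, the quotient is a single point. If $a\equiv0$, it is isometric to Mather's quotient Aubry set; see Section \ref{sec:bound}.

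Our main result is the following classification, where $\dim$ is the topological (covering) dimension.

\begin{theorem}\label{thm:main}
Let $n\ge2$, and let $Z$ be a nonempty compact metric space. The following are equivalent.
\begin{enumerate}
\item[(i)] $Z$ is homeomorphic to $\cQ(a,H)$ for some $a$ and $H$ on $\T^n$ that satisfy Assumptions \ref{A1}--\ref{A3}.
\item[(ii)] $Z$ is homeomorphic to $\cQ(0,H)$ for a Hamiltonian
\begin{equation}\label{HXV}
H(x,p)=\tfrac12|p|^2+X(x)\cdot p-V(x),\qquad X\in C^\infty(\T^n;\R^n),\quad V\in C^\infty(\T^n).
\end{equation}
\item[(iii)] $2\dim Z+2\le n$.
\end{enumerate}
\end{theorem}

For example, an interval, a circle, and the Menger curve all occur on $\T^4$, and none of them occurs on $\T^3$. A compact $m$-dimensional manifold occurs precisely when $n\ge 2m+2$. The theorem follows from two quantitative results. The first one limits the size of the quotient.

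\begin{theorem}\label{thm:bound}
Under Assumptions \ref{A1}--\ref{A3}, the $\frac{n-1}{2}$-dimensional Hausdorff measure of $\cQ(a,H)$ is zero.
\end{theorem}

The second one takes up most of the paper. In its statement, $\cA$ is the projected Aubry set and $h$ is the Peierls barrier; both are recalled in Section \ref{sec:bound}.

\begin{theorem}\label{thm:real}
Let $m\ge1$ and $n\ge2m+2$, and let $Z$ be a nonempty compact metric space with $\dim Z\le m$. Take $a\equiv0$. There exist a Hamiltonian \eqref{HXV} with $c=0$, a topological embedding $Z\subset\R^{2m+1}$, a continuous surjection $\pi:\cA\to Z$, and $C>0$ such that, for $x,y\in\cA$,
\begin{equation}\label{real}
|\pi(x)-\pi(y)|\le Ch(x,y),\qquad\text{and}\qquad
\delta(x,y)=0\iff\pi(x)=\pi(y).
\end{equation}
Moreover, for every $\psi:Z\to\R$ with Lipschitz constant at most $1/C$, there is a large time profile equal to $\psi\circ\pi$ on $\cA$.
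\end{theorem}

\begin{remark}
For first-order equations, the torus plays no special role. Lemma \ref{lem:FFR} holds on any closed connected manifold, and our construction takes place in an embedded copy of $\T\times\R^{n-1}$. Hence, (iii) also characterizes the quotient Aubry sets of smooth Tonelli Hamiltonians on any given closed connected manifold of dimension $n\ge2$.
\end{remark}

\subsection{Earlier results and methods}

In the first-order case, Mather \cite{M04} constructed finitely differentiable Lagrangians whose quotient is an interval, in the spirit of Whitney's example \cite{W}. He asked whether the quotient is totally disconnected for $C^\infty$ Lagrangians. Affirmative answers were obtained in low dimensions by Mather \cite{M03} and, for $n\le3$, by Fathi, Figalli, and Rifford \cite{FFR}. Mechanical Lagrangians were treated in \cite{S,FFR}, and a geometric approach was given in \cite{CW}. Theorem \ref{thm:main} shows that the range $n\le3$ is optimal and that, in each dimension, the bound (iii) is the only topological restriction.

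When $a\equiv0$, Theorem \ref{thm:bound} follows from the argument that \cite{FFR} uses for $n=3$, and we claim no novelty for that case. Our contribution to this theorem is the reduction of degenerate viscous equations to first-order ones.

To prove Theorem \ref{thm:real}, we store the digits of a point of $Z$ in nested boxes in $\R^{2m+1}$. At generation $k$, the boxes shrink by a factor of order $N_k\to\infty$ in $2m$ directions, but only by a fixed factor in the remaining one. Therefore, a $C^\infty$ map can read every digit from the long direction. Passing to the next generation multiplies the action of a perturbation by at most $CN_k^2$, whereas the base of the expansion is $KN_k^2$. The constant $C$ does not depend on $K$, and this gives the inequality in \eqref{real}. Special recurrent orbits then identify the different expansions of a point.

Realizing prescribed maps as renormalized iterates of H\'enon-like maps is an idea of Turaev \cite{T}; see also \cite{BGH}. Updating digits at geometrically decreasing frequencies is familiar from real-time counters \cite{SV}. We do not use results from these three papers.

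\medskip
We prove Theorem \ref{thm:bound} in Section \ref{sec:bound}. In Section \ref{sec:symb}, we associate a symbolic system with $Z$, and in Section \ref{sec:smooth}, we realize it by a smooth diffeomorphism. Section \ref{sec:chains} contains the key estimate for approximate orbits. Theorems \ref{thm:real} and \ref{thm:main} are proved in Section \ref{sec:proof}. An elementary construction with shears is deferred to Appendix \ref{app}.

\section{The dimension bound}\label{sec:bound}

We first recall some first-order weak KAM theory; see \cite[Sections 1--2]{FFR} and \cite{FS}. Suppose that $a\equiv0$ and $c=0$. Let $h_t(x,y)$ be the least action of a curve that joins $x$ to $y$ in time $t$. Set
\[
h=\liminf_{t\to\infty}h_t,\qquad \cA=\{x\,:\,h(x,x)=0\}.
\]
The set $\cA$ is compact, and $h(x,\cdot)\in\cS$. On $\cA\times\cA$, we have $\delta(x,y)=h(x,y)+h(y,x)$, and the supremum in \eqref{delta} is unchanged if $v$ and $w$ range over subsolutions. Every subsolution $w$ is differentiable on $\cA$ and satisfies $H(x,Dw)=0$ there. Furthermore, $\cA$ carries a flow with velocity $D_pH(x,Dw)$, and $\delta$ vanishes along its orbits.

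The invariant probability measures of this flow are the projections of the minimizing holonomic measures. Each class of $(\cA,\delta)$ is compact and invariant, so it meets $\cM_0$. Consequently, $\cQ(0,H)$ is isometric to the quotient of $(\cA,\delta)$.

\begin{lemma}[Fathi--Figalli--Rifford]\label{lem:FFR}
Theorem \ref{thm:bound} holds if $a\equiv0$.
\end{lemma}

\begin{proof}
Because $H$ is smooth, the image in the quotient of the fixed points of the flow has Hausdorff dimension zero \cite[Theorem 1.2]{FFR}. Every other orbit in $\cA$ meets one of countably many smooth transversal discs of dimension $n-1$. On $\cA$, we have Mather's estimate $\delta(x,y)\le C|x-y|^2$ \cite[Section 2.1]{FFR}. Ferry's lemma \cite[Appendix A]{FFR} states that a subset of $\R^{n-1}$, equipped with a semi-distance that satisfies this estimate, has zero $\frac{n-1}2$-dimensional Hausdorff measure. We apply it to each disc.
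\end{proof}

Now, we allow any $a\ge0$. The next lemma produces a smooth first-order Hamiltonian for which all the profiles are subsolutions.

\begin{lemma}\label{lem:sub}
There exists $C_*>0$ such that every $v\in\cS$ is a viscosity subsolution of $H(x,Dv)-C_*a(x)=0$.
\end{lemma}

\begin{proof}
Let $r$ exceed the common Lipschitz constant of $\cS$. Set $\tilde H=\chi(p)H+\psi(p)$, where $\chi\in C_c^\infty$ equals $1$ for $|p|\le r+1$. We take $\psi$ smooth, convex, of quadratic growth, zero for $|p|\le r$, and with a sufficiently large Hessian for $|p|\ge r+1$. Then, $D^2_{pp}\tilde H\ge\theta I$ for some $\theta>0$, and $D^2_{xp}\tilde H$ and $D^2_{xx}\tilde H$ are bounded. Each $v\in\cS$ also solves Problem \ref{P2} for $\tilde H$.

Let $v^\eta$ be a standard mollification of $v$, and let $u$ be the smooth solution of
\[
u_t-(a+\ep)\Delta u+\tilde H(x,Du)=0,\qquad u(\cdot,0)=v^\eta.
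\]
The function $z=\Delta u$ satisfies
\begin{align*}
&z_t-(a+\ep)\Delta z+(D_p\tilde H-2Da)\cdot Dz\\
&\qquad=z\Delta a-\tr\big(D^2_{pp}\tilde H(D^2u)^2\big)-2\tr\big(D^2_{xp}\tilde HD^2u\big)-\Delta_x\tilde H
\le C-\frac{\theta}{2n}z^2,
\end{align*}
with $C$ independent of $v,\eta,\ep$. The maximum principle gives $z\le C'+2n/(\theta t)$. Hence, $u_t+\tilde H(x,Du)\le C_*(a+\ep)$ for $t>1$. As $\ep\to0$ and then $\eta\to0$, $u$ converges locally uniformly to $v$. The claim follows from the stability of subsolutions.
\end{proof}

By the superlinear growth of $L$, the generalized Mather measures form a weakly compact convex set.

\begin{lemma}\label{lem:extreme}
Let $\mu$ be a generalized Mather measure, and let $\nu$ be its projection.
\begin{enumerate}
\item[(i)] If $O$ is a component of $\{a>0\}$ and $\nu(O)>0$, then $O\subset\supp\nu$.
\item[(ii)] If $\mu$ is an extreme point, then $\delta=0$ on $\supp\nu\times\supp\nu$.
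\end{enumerate}
\end{lemma}

\begin{proof}
Let $v\in\cS$. By the commutation lemma of \cite{MT1}, see also \cite[Proposition A.1]{GMT}, we have $-a\Delta v^\eta+H(x,Dv^\eta)\le C\eta^{1/2}$. Write
\[
L+\cL v^\eta=\big[L+H(x,Dv^\eta)-q\cdot Dv^\eta\big]+\big[a\Delta v^\eta-H(x,Dv^\eta)\big].
\]
The left-hand side has integral zero, the first bracket is nonnegative, and the second one is at least $-C\eta^{1/2}$. Thus, both brackets tend to zero in $L^1(\mu)$. In $\{a>0\}$, $v$ is smooth by elliptic regularity. Therefore,
\begin{equation}\label{graph}
q=D_pH(x,Dv(x))\quad\text{for $\mu$-a.e. $(x,q)$ with $a(x)>0$}.
\end{equation}
In particular, $q$ is bounded there.

Suppose that $y\in O\setminus\supp\nu$, and that $\overline B(y,r)\subset O$ with $r<1/2$. Let $s=(r^2-|x-y|^2)_+$. For a large integer $k$,
\[
\cL(s^k)=ks^{k-2}\big[4(k-1)a|x-y|^2-2nas+2s\,q\cdot(x-y)\big]
\]
is positive $\mu$-a.e.\ over $B(y,r)$ and vanishes elsewhere. Its integral is zero, so $\nu(B(y,r))=0$. Hence, $O\setminus\supp\nu$ is both open and closed in $O$, which proves (i).

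Next, let $\phi=v-w$ with $v,w\in\cS$. By the first paragraph, $\cL\phi^\eta\to0$ in $L^1(\mu)$. By \eqref{graph} and Assumption \ref{A2}, $aD\phi^\eta\to0$ boundedly and $\mu$-a.e. Thus, for $\varphi\in C^2(\T^n)$,
\[
0=\int\cL(\phi^\eta\varphi)\,d\mu
=\int\big(\phi^\eta\cL\varphi+\varphi\cL\phi^\eta+2aD\phi^\eta\cdot D\varphi\big)\,d\mu
\longrightarrow\int\phi\,\cL\varphi\,d\mu .
\]
For small $\ep$, the two probability measures $(1\pm\ep(\phi-\int\phi\,d\nu))\mu$ are therefore holonomic. Their actions are nonnegative and add up to zero, so both are minimizers. If $\mu$ is extreme, $\phi$ must be constant on $\supp\nu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bound}]
Let $x\in\cM_0$. By the Krein--Milman theorem, there are extreme generalized Mather measures $\mu_j$, with projections $\nu_j$, and points $x_j\in\supp\nu_j$ that converge to $x$. A subsequence of $\mu_j$ converges to a generalized Mather measure $\mu$, with projection $\nu$. Lemma \ref{lem:extreme}(ii) gives $\int\delta(x_j,y)\,d\nu_j(y)=0$. In the limit, we find that $\supp\nu$ lies in the class of $x$.

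If $\nu(\{a>0\})>0$, this class contains a component of $\{a>0\}$, by Lemma \ref{lem:extreme}(i). There are at most countably many such classes.

Otherwise, $\mu$ is holonomic for the first-order problem, and $\int(L+C_*a)\,d\mu=0$. Together with Lemma \ref{lem:sub}, this shows that $H'=H-C_*a$ has first-order ergodic constant $0$ and that $\mu$ is a minimizing measure for $H'$. Hence, the class of $x$ meets the Aubry set $\cA'$ of $H'$. By Lemma \ref{lem:sub}, $\delta$ is bounded on $\cA'\times\cA'$ by the semi-distance associated with $H'$. Therefore, the classes of this second kind form a $1$-Lipschitz image of a subset of $\cQ(0,H')$. We conclude by Lemma \ref{lem:FFR}.
\end{proof}

\section{A symbolic model}\label{sec:symb}

Here, we begin the proof of Theorem \ref{thm:real} by constructing a symbolic system whose continuous invariant functions are exactly the continuous functions on $Z$. Fix $m\ge1$ and $Z$ as in that theorem, and set $d=2m+1$. On $\R^d$, we use the maximum norm $|\cdot|$ and the standard basis $\be_1,\dots,\be_d$. In this section, $B_k\ge4$ are arbitrary integers, and $P\ge6$ is any integer with $P\equiv2\pmod4$.

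\subsection{Expansions}

A coordinate of $b\in\{0,\dots,B_k-1\}^d$ is \emph{inner} if it is neither $0$ nor $B_k-1$. Let $\sD_k$ be the set of those $b$ that have at most $m$ inner coordinates. An \emph{expansion} of $z\in[0,1]^d$ is a sequence $b^k\in\{0,\dots,B_k-1\}^d$ with $z=\sum_{k\ge1}b^k/(B_1\cdots B_k)$. The next lemma is a version of the classical embedding into Menger's compactum; compare \cite[Section 1.11]{E}.

\begin{lemma}\label{lem:embed}
The space $Z$ can be embedded in $[0,1]^d$ so that every expansion of every point of $Z$ satisfies $b^k\in\sD_k$ for all $k$.
\end{lemma}

\begin{proof}
By N\"obeling's theorem \cite[Chapter V]{HW}, we may assume that $Z\subset[0,1]^d$ and that each point of $Z$ has at most $m$ rational coordinates. We construct nested partitions of $[0,1]$ into $B_1\cdots B_k$ intervals. Given the partition of order $k-1$, choose a rational number in the open middle third of each interval. By compactness, there is $\ep>0$ such that no point of $Z$ has $m+1$ coordinates within $\ep$ of this finite set. In each interval, place $B_k-1$ new division points in the middle third and within $\ep$ of the chosen number.

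The mesh tends to zero. Thus, an increasing homeomorphism $g$ of $[0,1]$ maps all these partitions onto the uniform ones. If an expansion of $g(z_i)$ has an inner $k$-th digit, then $z_i$ lies between two new division points of the same interval. Hence, applying $g$ to each coordinate gives the required embedding.
\end{proof}

From now on, $Z$ is embedded in this way.

\subsection{The dynamics}

Let
\[
E=\{0\}\cup\{\uparrow_i,\Uparrow_i,\downarrow_i,\Downarrow_i\,:\,1\le i\le d\}
\]
be a set of $4d+1$ \emph{flags}. Set $[\downarrow_i]=[\Downarrow_i]=-\be_i$, and $[e]=0$ for the other flags. The \emph{states} of level $k$ are the elements of $\sS_k=E\times\sD_k$, and their values are
\[
\val_k(e,b)=b+B_k[e].
\]
Note that $|\val_k|\le B_k$. We define a permutation $\tau_k$ of the triples $(e,b,e')\in\sS_k\times E$ by listing its nontrivial cycles. For each $i$, we display only the coordinate $b_i$; the others do not change.
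\begin{gather}
(\uparrow_i,B_k-1,0)\leftrightarrow(0,B_k-1,\uparrow_i),\qquad
(\downarrow_i,B_k-1,0)\leftrightarrow(0,0,\downarrow_i),\label{R1}\\
(0,r,\Uparrow_i)\to(0,r,\uparrow_i)\to(0,r+1,\Downarrow_i)\to(0,r+1,\downarrow_i)\to(0,r,\Uparrow_i).\label{R2}
\end{gather}
The cycle \eqref{R2} is present when $0\le r\le B_k-2$ and both digit vectors belong to $\sD_k$. These cycles are disjoint, and
\begin{equation}\label{conserve}
\tau_k\text{ preserves }\val_k(e,b)+[e'].
\end{equation}
On sequences of states, $\tau_k$ acts on the state of level $k$ and on the flag of level $k+1$.

Let $\Sigma_k=\prod_{j\ge k}(\{0,\dots,P-1\}\times\sS_j)$. We write its points as $(c_j,s_j)_{j\ge k}$ and call $(c_j)$ the \emph{clock}. The map $\phi_k:\Sigma_k\to\Sigma_k$ adds $1$ to $c_k$, with carries in base $P$. In addition, it applies $\tau_j$ to the states if, before the addition,
\[
c_k=\dots=c_j=P-1\quad\text{and}\quad c_{j+1}=0 .
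\]
This happens for at most one $j\ge k$. The map $\phi_k$ is a homeomorphism. By \eqref{conserve}, it preserves the continuous function
\begin{equation}\label{pi}
\pi_k=\sum_{j\ge k}\frac{\val_j(s_j)}{B_k\cdots B_j}=\frac{\val_k(s_k)+\pi_{k+1}}{B_k},\qquad|\pi_k|\le2.
\end{equation}
We say that a point is \emph{recurrent} if it is a limit of its own iterates along times that tend to $-\infty$.

\begin{proposition}\label{prop:symb}
There is a compact set $\Sigma_Z=\phi_1(\Sigma_Z)\subset\Sigma_1$ with $\pi_1(\Sigma_Z)=Z$ in which the recurrent points are dense and on which every continuous invariant function is a function of $\pi_1$.
\end{proposition}

\begin{proof}
We identify the clock with the $P$-adic integer $t=\sum c_jP^{j-1}$ and write points of $\Sigma_1$ as $(t,\bs)$. Then, $\tau_j$ is applied in the steps that arrive at a clock $t\equiv P^j\pmod{P^{j+1}}$. Let $\Theta_k$ be the composition of the permutations applied while the clock runs from $0$ to $P^{k+1}-1$. We have
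\begin{equation}\label{Theta}
\Theta_0=\mathrm{id},\qquad\Theta_k=\Theta_{k-1}^{P-1}\tau_k\Theta_{k-1}.
\end{equation}
No permutation is applied on arrival at $-lP^{k+1}$ for $0\le l\le3$. Hence,
\begin{equation}\label{back}
\phi_1^{-lP^{k+1}}(0,\bs)=(-lP^{k+1},\Theta_k^{-l}\bs)\qquad\text{for }1\le l\le4.
\end{equation}

We regard expansions as sequences of states with zero flags. They are fixed by every $\tau_k$. Let $\Sigma'$ be the compact set of all $(t,\bb)$ such that $\bb$ is an expansion of a point of $Z$. For each such $\bb$, the points $(t,\bb)$ form a minimal set.

Consider two expansions $\bb^-,\bb^+$ of a point of $Z$ that differ only in the coordinate $i$. Label them so that, in this coordinate, they agree before some level $j$ and then continue as
\[
(r,B_{j+1}-1,B_{j+2}-1,\dots)\qquad\text{and}\qquad(r+1,0,0,\dots),
\]
respectively. For $k\ge j$, let $\bs_k^-$ be $\bb^-$ with the flag $\uparrow_i$ at level $k+1$. Let $\bs_k^+$ have the digits of $\bb^+$ up to level $k$, the digits of $\bb^-$ afterwards, and the flag $\downarrow_i$ at level $k+1$. All the other flags are zero. Finally, let $\bo^\pm$ be $\bs_j^\pm$ with its arrow doubled.

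On this family, $\tau_k$ is the identity for $k<j$. The permutation $\tau_j$ acts by $\bo^\pm\mapsto\bs_j^\pm\mapsto\bo^\mp$. For $k>j$, $\tau_k$ exchanges $\bs_{k-1}^\pm$ with $\bs_k^\pm$. In each case, the remaining members are fixed. We claim that
\begin{equation}\label{four}
\Theta_k:\ \bo^\pm\mapsto\bs_k^\pm\mapsto\bo^\mp\qquad\text{for all }k\ge j.
\end{equation}
This is clear for $k=j$. Suppose that it holds for $k-1$. Because $\Theta_{k-1}$ fixes $\bs_k^\pm$ and $P-1\equiv1\pmod4$, \eqref{Theta} gives $\Theta_k=\Theta_{k-1}\tau_k\Theta_{k-1}$ on $\{\bo^\pm,\bs_{k-1}^\pm,\bs_k^\pm\}$. This yields \eqref{four}.

Now, let $k\to\infty$ in \eqref{back} with $\bs=\bo^-$ and $l=4,3,1$. We find that $(0,\bo^-)$ is recurrent and that its orbit accumulates at both $(0,\bb^-)$ and $(0,\bb^+)$.

Let $\Sigma_Z$ be the closure of the union of $\Sigma'$ and the orbits of all the points $(0,\bo^-)$ obtained in this way. Then, $\pi_1(\Sigma_Z)=Z$, and the recurrent points are dense. Let $F$ be continuous and invariant on $\Sigma_Z$. By minimality, $F(t,\bb)$ does not depend on $t$. By the preceding paragraph, $F(0,\bb^-)=F(0,\bo^-)=F(0,\bb^+)$. We can pass between any two expansions of a point by changing one coordinate at a time. Hence, $F=\tilde F\circ\pi_1$ on $\Sigma'$, where $\tilde F$ is continuous by compactness. The same identity holds on the added orbits and, by continuity, on $\Sigma_Z$.
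\end{proof}

\section{A smooth realization of the symbolic model}\label{sec:smooth}

In this section, we conjugate $\phi_k$ to the restriction of a smooth diffeomorphism of $\R^d$. Let $Q_r=[-r,r]^d$ and $R(x_1,\dots,x_d)=(x_2,\dots,x_d,x_1)$. Because $d$ is odd, $\det R=1$. For a smooth function $G:\R\to\be_1^\perp\subset\R^d$, we define the diffeomorphism
\[
F_G(x)=R\big(x+G(x_1)\big).
\]

\subsection{One level of the construction}

For an integer $K\ge2$, to be fixed in \eqref{K}, set
\[
J_0=(3K)^d,\qquad J=(4d+1)J_0,\qquad N_k=J+k,\qquad B_k=KN_k^2.
\]
We number the flags from $0$ to $4d$, and we add a symbol $*=4d+1$ with $[*]=0$. For $b\in\sD_k$, let $\type(b)\in\{0,\dots,3^d-1\}$ record whether each coordinate is $0$, inner, or $B_k-1$. We regard $\sS_k$ as a subset of the grid
\[
\sG_k=\{0,\dots,J-1\}\times\{0,\dots,N_k-1\}^{2m}
\]
as follows. The state $(e,b)$ corresponds to the point $\al$ with
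\begin{equation}\label{code}
\al_1=J_0e+K^d\type(b)+\sum_{i=1}^dK^{i-1}\lfloor b_i/N_k^2\rfloor .
\end{equation}
For $1\le r\le m$, the pair $(\al_{2r},\al_{2r+1})$ consists of the last two digits, in base $N_k$, of the $r$-th inner coordinate of $b$. It is $(0,0)$ if there is no such coordinate. This encoding is injective.

The flag of any $\al\in\sG_k$ is $e=\lfloor\al_1/J_0\rfloor$. If $\al\notin\sS_k$, we set $\val_k(\al)=B_k[e]$. Changing the flag from $e$ to $\tilde e$ means adding $(\tilde e-e)J_0$ to $\al_1$. This operation preserves $\sS_k$ and its complement, and it adds $B_k([\tilde e]-[e])$ to the value. We extend $\tau_k$ by the identity to $\sG_k\times(E\cup\{*\})$, so \eqref{conserve} still holds. Finally, set
\[
M_k=\operatorname{diag}(J^{-1},N_k^{-1},\dots,N_k^{-1}),\qquad j^k_\al(y)=M_k(100\al+y).
\]
The boxes $j^k_\al(Q_5)$, $\al\in\sG_k$, are disjoint subsets of $Q_{100}$.

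The following proposition is proved in Appendix \ref{app}. It is essential that $P$ and $A$ depend neither on $K$ nor on $k$.

\begin{proposition}\label{prop:program}
There exist integers $A\ge100$ and $P>2d$, depending only on $d$, with $d\mid P$ and $P\equiv2\pmod4$, that have the following property. Let $K\ge2$ and $0<\sigma\le1/(4d+1)$. Let $Y^\kappa\subset[-1,1]$, $\kappa\in E\cup\{*\}$, be disjoint compact sets with $Y^e=Y^0+e\sigma$ for $e\in E$. Set $\Omega^\kappa=Y^\kappa\times[-4,4]^{d-1}$.

Then, there are constants $\gamma_0\in(0,1]$ and $C_r$ and, for each $k$, smooth functions $\psi_0,\dots,\psi_{P-1}:\R\to\be_1^\perp$ such that the following hold, with $\Pi_c=F_{\psi_{c-1}}\circ\dots\circ F_{\psi_0}$.
\begin{enumerate}
\item[(i)] $\psi_0=\dots=\psi_{d-1}=0$, \ $100+\sum_c\sup|\psi_c|\le A$, and $\|\psi_c\|_{C^r}\le C_rN_k^r$.
\item[(ii)] If $\tau_k(\al,\kappa)=(\tilde\al,\tilde\kappa)$ and $y\in\Omega^\kappa$, then
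\[
\Pi_P(j^k_\al y)=j^k_{\tilde\al}\big(R(y+(\tilde\kappa-\kappa)\sigma\be_1)\big).
\]
\item[(iii)] There are matrices $U_c$ with $\|U_c^{\pm1}\|\le2$ such that $\Pi_c\circ j^k_\al$ is affine on each $\Omega^\kappa$, with linear part $T_c=R^cM_kU_c$. On the ball of radius $\gamma_0/N_k$ about any point of $\Pi_c(j^k_\al\Omega^\kappa)$, the map $F_{\psi_c}$ is affine, with linear part $T_{c+1}T_c^{-1}$.
\end{enumerate}
\end{proposition}

\subsection{Renormalization}

Let $p_*=1/(8P^3)$ and $p_c=p_*(c+2Pc^2)\in[0,1/4]$ for $0\le c<P$. We read the index $c$ modulo $P$. The sum $p_c+p_{c'}$ determines $c+c'$ and $c^2+c'^2$. Thus,
\begin{equation}\label{sidon}
p_c+p_{c'}\text{ determines the unordered pair }\{c,c'\}.
\end{equation}
We fix
\begin{equation}\label{K}
\rho=\frac{p_*}{100dA},\qquad K\ge\frac{100P}{\rho^2},\qquad
\ell=\frac\rho J,\qquad\lambda_k=\frac\rho{N_k},\qquad\sigma=100\ell J_0.
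\end{equation}
The intervals $I_c=[p_c-2\rho A,p_c+2\rho A]$ are disjoint. We apply Proposition \ref{prop:program} with
\[
Y^e=\bigcup_{eJ_0\le i<(e+1)J_0}\ell\,(100i+[-3,3])\subset I_0\quad(e\in E),\qquad
Y^*=\bigcup_{c\ne0}I_c,
\]
and we write $Y=\bigcup_\kappa Y^\kappa$. For $r\in\{2,3\}$, let $Y_k(r)\subset Y$ be the union of the intervals
\[
\begin{cases}
\ell\,(100i+[-r,r]),&0\le i<J,\\
p_c+\lambda_k(100i+[-r,r]),&1\le c<d,\quad0\le i<N_k,\\
p_c+(r-1)\rho A\,[-1,1],&d\le c<P.
\end{cases}
\]
Using cutoff functions, we choose $g_k:\R\to\be_1^\perp$ and $w_k:\R\to[0,1]$, smooth and supported in $[-4,4]$, such that $|g_k|\le1/2$ and
\begin{gather*}
g_k(\xi)=p_{c+1}\be_2-p_{c-1}\be_d+\rho\,\psi_c\Big(\frac{\xi-p_c}\rho\Big)\quad\text{on }I_c,\\
w_k=0\quad\text{on }Y_k(2),\qquad w_k=1\quad\text{on }[-3,3]\setminus Y_k(3).
\end{gather*}
Here, the $\psi_c$ are those of level $k$. After increasing $C_r$, we may assume that the $C^r$ norms of $g_k$ and $w_k$ are at most $C_rN_k^r$. Next, we define $G_k$ and $W_k$ by iterating the relation
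\begin{equation}\label{GW}
(G_k,W_k)(\xi)=(g_k,w_k)(\xi)+\lambda_k\sum_{i=0}^{J-1}(G_{k+1},W_{k+1})\Big(\frac\xi\ell-100i\Big).
\end{equation}
In the resulting series, the copies of $(g_j,w_j)$ have disjoint supports for each fixed $j$. Their sum has $C^r$ norm at most
\[
C_rN_j^r\prod_{i=k}^{j-1}\lambda_i\ell^{-r}.
\]
Because $\ell$ is fixed and $\lambda_i\to0$, these bounds are summable for every $r$. Hence, $G_k$ and $W_k$ are $C^\infty$. Moreover, $|G_k|\le1$, $0\le W_k\le2$, and the sum in \eqref{GW} is supported in $I_0$. For $0\le i<J$ and $|\zeta|\le4$, we obtain
\begin{equation}\label{slot}
\begin{aligned}
G_k(\ell(100i+\zeta))&=p_1\be_2-p_{P-1}\be_d+\lambda_kG_{k+1}(\zeta),\\
W_k(\ell(100i+\zeta))&=w_k(\ell(100i+\zeta))+\lambda_kW_{k+1}(\zeta).
\end{aligned}
\end{equation}
In particular,
\begin{equation}\label{per}
G_k(\xi+(\tilde e-e)\sigma)=G_k(\xi)\qquad\text{for }\xi\in Y^e\text{ and }e,\tilde e\in E.
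\end{equation}
Finally, set
\[
f_k=F_{G_k},\qquad\bp_c=p_c\be_1+p_{c-1}\be_d,\qquad\iota^k_\al=\bp_0+\rho j^k_\al.
\]
Changing the flag of $\al$ from $e$ to $\tilde e$ translates $\iota^k_\al$ by $(\tilde e-e)\sigma\be_1$.

\begin{lemma}\label{lem:renorm}
Let $\al\in\sG_k$, and suppose that $y=z+G_{k+1}(z_1)\in\Omega^\kappa$. Then,
\begin{equation}\label{orbit}
f_k^c(\iota^k_\al z)=\bp_c+\rho\,\Pi_c(j^k_\al y)\in\bp_c+\rho Q_A\qquad\text{for }1\le c\le P.
\end{equation}
Moreover, if $\tau_k(\al,\kappa)=(\tilde\al,\tilde\kappa)$ and $\tilde z=z+(\tilde\kappa-\kappa)\sigma\be_1$, then
\begin{equation}\label{renorm}
f_k^P(\iota^k_\al z)=\iota^k_{\tilde\al}(f_{k+1}\tilde z).
\end{equation}
\end{lemma}

\begin{proof}
We have $R(\bp_c+p_{c+1}\be_2-p_{c-1}\be_d)=\bp_{c+1}$ and $\lambda_kG_{k+1}=\rho M_kG_{k+1}$. Thus, \eqref{slot} gives \eqref{orbit} for $c=1$. For $1\le c<P$, $G_k=g_k$ on $I_c$, so
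\begin{equation}\label{step}
f_k(\bp_c+\rho x)=\bp_{c+1}+\rho F_{\psi_c}(x)\qquad\text{if }|x_1|\le2A.
\end{equation}
Because $\Pi_c(Q_{100})\subset Q_A$, \eqref{orbit} follows by induction. Proposition \ref{prop:program}(ii) and \eqref{per} give \eqref{renorm}.
\end{proof}

\begin{proposition}\label{prop:conj}
There are compact sets $\Lambda_k=f_k(\Lambda_k)\subset Q_1$ such that
\begin{equation}\label{Lambda}
\Lambda_k=\bigsqcup_{0\le c<P,\ \al\in\sS_k}f_k^c\iota^k_\al(\Lambda_{k+1}).
\end{equation}
The address map $\Lambda_k\to\Sigma_k$ obtained by iterating \eqref{Lambda} is a homeomorphism that conjugates $f_k$ to $\phi_k$. Furthermore, $W_k(x_1)=0$ for $x\in\Lambda_k$.
\end{proposition}

\begin{proof}
Let $\Lambda_k^0=\{x\in Q_1\,:\,x_1\in Y\}$ and $\Lambda_k^{j+1}=\bigcup_{c,\al}f_k^c\iota^k_\al(\Lambda_{k+1}^j)$. If $z\in\Lambda^0_{k+1}$, Lemma \ref{lem:renorm} applies with $y\in Q_2$. Since $\Pi_c=R^c$ for $c<d$, the point $x=f_k^c\iota^k_\al z$ lies in $Q_1$ and satisfies
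\begin{equation}\label{inY2}
x_1\in Y_k(2)\cap I_c\qquad\text{for }0\le c<P.
\end{equation}
Hence, the compact sets $\Lambda_k^j$ decrease in $j$. Pieces with different $c$ are disjoint by \eqref{inY2}, and pieces with the same $c$ are disjoint because $f_k$ is injective. Therefore, $\Lambda_k=\bigcap_j\Lambda_k^j$ satisfies \eqref{Lambda}, and the address map is continuous and onto.

By \eqref{renorm}, $f_k^P\iota^k_\al z\in\iota^k_{\tilde\al}(Q_2)\subset\Lambda_k^0$. Thus, $f_k(\Lambda_k^1)\subset\Lambda_k^0$. Now, let $z\in\Lambda_{k+1}^j$ with $j\ge1$. If the first clock digit of $z$ is not zero, then $\kappa=*$, $\tilde\al=\al$, and $\tilde z=z$. Otherwise, $\kappa$ is the first flag of $z$, and $\tilde z\in\Lambda_{k+1}^j$ is obtained by changing that flag to $\tilde\kappa$. By induction, \eqref{renorm} gives $f_k(\Lambda_k^{j+1})\subset\Lambda_k^j$, and so $f_k(\Lambda_k)\subset\Lambda_k$. The same description shows that $f_k$ acts on addresses as $\phi_k$.

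Let $\theta_k\le2$ be the supremum of the distances between points of $\Lambda_k$ that have the same address. If $z,z'\in\Lambda_{k+1}$ have the same address, so do $f_{k+1}z$ and $f_{k+1}z'$. In \eqref{orbit}, we have $y=R^{-1}f_{k+1}z$. Hence, Proposition \ref{prop:program}(iii) gives $\theta_k\le2\rho\,\theta_{k+1}$ for all $k$. Thus, $\theta_k=0$, and the address map is a homeomorphism. Because $\phi_k$ is onto, $f_k(\Lambda_k)=\Lambda_k$.

Finally, \eqref{slot} and \eqref{inY2} give $\sup_{\Lambda_k}W_k(x_1)\le\lambda_k\sup_{\Lambda_{k+1}}W_{k+1}(x_1)$. These suprema are bounded, so they vanish.
\end{proof}

In what follows, we regard $\pi_k$ as a function on $\Lambda_k$.

\section{Estimates for approximate orbits}\label{sec:chains}

Here, we bound the change of $\pi_1$ along an approximate orbit by the sum of the squares of its errors. In view of \eqref{renorm}, we must allow the first flag to be changed from outside.

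A \emph{chain of level $k$} is a sequence of pairs $(x^t,\tilde x^t)$ of points of $\R^d$, indexed by $\{0,\dots,T\}$ or by $\Z$, with $|x_1^t|\le3$. For each $t$, we require one of the following alternatives, which also define $\eta_t$:
\begin{itemize}
\item $\tilde x^t=x^t$, and $\eta_t=0$;
\item $x_1^t\in Y^e$ and $\tilde x^t=x^t+(\tilde e-e)\sigma\be_1$ for some $e,\tilde e\in E$, and $\eta_t=[\tilde e]-[e]$.
\end{itemize}
Thus, $|\eta_t|\le1$. The \emph{errors} and the \emph{cost} of the chain are
\[
r_t=|x^{t+1}-f_k(\tilde x^t)|+W_k(x_1^t),\qquad\cE=\sum_tr_t^2.
\]
For a finite chain, sums run over $0\le t<T$. Set $\ep_k=\gamma_1N_k^{-2}$, where $\gamma_1=\rho\gamma_0/(4P)$. We first show that a chain with small errors can be renormalized.

\begin{lemma}\label{lem:chain}
Consider a chain of level $k$ whose errors are at most $\ep_k$. The times $t\le T-3d$ with $x_1^t\in I_0$ form an arithmetic progression $(t_l)$ of step $P$, possibly empty. For a chain on $\Z$, there is no restriction on $t$, and the progression is infinite in both directions.

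There are unique $\al^l\in\sG_k$ and $z^l\in Q_5$ with $x^{t_l}=\iota^k_{\al^l}(z^l)$. For suitable $\tilde z^l$, the pairs $(z^l,\tilde z^l)$ form a chain of level $k+1$ whose data $\eta_l'$, $r_l'$, and $\cE'$ satisfy
\begin{gather}
\val_k(\al^{l+1})-\val_k(\al^l)=B_k\eta_{t_l}-\eta'_l,\label{balance}\\
r'_l\le\frac{5N_k}\rho\sum_{c=0}^{P-1}r_{t_l+c},\qquad\cE'\le\frac{B_k}4\,\cE.\label{gain}
\end{gather}
\end{lemma}

\begin{proof}
\emph{Step 1: the clock advances.}
For $t<T$, we have $w_k(x_1^t)<1$. Hence, $x_1^t\in Y_k(3)\cap I_{c_t}$ for a unique $c_t\in\Z/P\Z$. Also, $\tilde x_1^t\in I_{c_t}$, and $\tilde x^t=x^t$ unless $c_t=0$. Let $G_k^{(i)}$ denote the components of $G_k$. Following one coordinate for $i$ steps and using \eqref{per}, we obtain
\begin{equation}\label{follow}
\Big|x_1^{t+i}-x_{i+1}^t-\sum_{j=0}^{i-1}G_k^{(i+1-j)}(x_1^{t+j})\Big|\le i\ep_k\qquad\text{for }1\le i<d.
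\end{equation}
We use this at time $t+1$ with $i=d-1$, together with $|x_d^{t+1}-\tilde x_1^t|\le\ep_k$. On $I_c$, the function $G_k$ is within $\rho A$ of $p_{c+1}\be_2-p_{c-1}\be_d$. Therefore, for $t+d<T$,
\[
|p_{c_{t+d}}+p_{c_{t+1}-1}-p_{c_t}-p_{c_{t+d-1}+1}|\le(d+3)\rho A+d\ep_k<p_*.
\]
The left-hand side is an integer multiple of $p_*$, so it vanishes. Let $\omega_t=c_{t+1}-c_t-1\in\Z/P\Z$. If $\omega_t=0$, then $\omega_{t+d-1}=0$. If $\omega_t\ne0$, then \eqref{sidon} gives
\begin{equation}\label{wrong}
c_{t+d}=c_t,\qquad c_{t+d-1}=c_{t+1}-2.
\end{equation}
In both cases, $\omega_{t+d-1}=-\omega_t$. Summing, we get $c_{t+2d-2}=c_t+2d-2$ for $t\le T-2d$. If $\omega_t\ne0$, then \eqref{wrong} at the times $t$ and $t+d-1$ gives $c_{t+2d-2}=c_t-2$. This is impossible because $P>2d$. Thus, $c_{t+1}=c_t+1$ for $t\le T-2d$, which proves the claims about $(t_l)$.

\emph{Step 2: the chain enters a box.}
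Let $t=t_l$. Since $x_1^t\in Y_k(3)\cap I_0$, we have $x_1^t=\ell(100\al_1+z_1)$ with $0\le\al_1<J$ and $|z_1|\le3$. By \eqref{slot},
\begin{equation}\label{Wchild}
W_{k+1}(z_1)\le r_t/\lambda_k<1.
\end{equation}
Hence, $z_1\in Y^\kappa$ for some $\kappa$. For $1\le i<d$, we have $c_{t+i}=i$ and $\psi_i=0$. Thus, \eqref{follow} and \eqref{slot} give
\[
\big|x_1^{t+i}-p_i-(x^t-\bp_0)_{i+1}-\lambda_kG_{k+1}^{(i+1)}(z_1)\big|\le d\ep_k\le\lambda_k.
\]
Moreover, $x_1^{t+i}-p_i\in\lambda_k(100\al_{i+1}+[-3,3])$ for some $0\le\al_{i+1}<N_k$. Consequently, $x^t=\iota^k_\al(z)$ with $\al\in\sG_k$ and $z+G_{k+1}(z_1)\in\Omega^\kappa$. In particular, $z\in Q_5$. We set $\al^l=\al$ and $z^l=z$.

\emph{Step 3: one period.}
We have $\tilde x^t=\iota^k_{\hat\al}(z)$, where $\hat\al$ differs from $\al$ at most in its flag, and $\val_k(\hat\al)=\val_k(\al)+B_k\eta_t$. Let $(\tilde\al,\tilde\kappa)=\tau_k(\hat\al,\kappa)$ and $\tilde z^l=z+(\tilde\kappa-\kappa)\sigma\be_1$. By \eqref{conserve}, $\val_k(\tilde\al)=\val_k(\hat\al)-\eta'_l$.

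Suppose that $t_{l+1}$ is defined, and let $v^c=x^{t+c}-f_k^c(\tilde x^t)$. Then, $|v^1|\le r_t$. By \eqref{orbit}, \eqref{step}, and Proposition \ref{prop:program}(iii), for $1\le c<P$,
\[
|v^{c+1}-T_{c+1}T_c^{-1}v^c|\le r_{t+c}\qquad\text{provided that }|v^c|\le\rho\gamma_0/N_k.
\]
We have $\|T_c\|\le2$ and $\|T_c^{-1}\|\le2N_k$. Hence, by induction on $c\le P$,
\[
|T_c^{-1}v^c|\le2N_k\sum_{i=0}^{c-1}r_{t+i},\qquad|v^c|\le4N_kP\ep_k=\rho\gamma_0/N_k.
\]
Because $T_P=M_kU_P$, \eqref{renorm} gives $x^{t+P}=\iota^k_{\tilde\al}(f_{k+1}\tilde z^l+v)$, where
\[
|v|=\rho^{-1}|U_PT_P^{-1}v^P|\le\frac{4N_k}\rho\sum_{c=0}^{P-1}r_{t+c}\le1.
\]
Since $f_{k+1}\tilde z^l\in Q_4$ and the boxes $\iota^k_\al(Q_5)$ are disjoint, we get $\al^{l+1}=\tilde\al$ and $z^{l+1}=f_{k+1}\tilde z^l+v$. This proves \eqref{balance} and, with \eqref{Wchild}, the first inequality in \eqref{gain}. Finally, the Cauchy--Schwarz inequality and \eqref{K} yield
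\[
\cE'\le25P\rho^{-2}N_k^2\,\cE\le\tfrac14KN_k^2\,\cE=\tfrac14B_k\cE.\qedhere
\]
\end{proof}

Next, we bound the total amount that can be added to a chain from outside. No smallness is assumed here.

\begin{lemma}\label{lem:flux}
There exist $C_1,C_2>0$, independent of $k$ and $T$, such that every finite chain of level $k$ satisfies
\[
\Big|\sum_t\eta_t\Big|\le C_1+C_2N_k^4\cE.
\]
\end{lemma}

\begin{proof}
Let $C_1=6d+4$ and $C_2=2(C_1+1)/\gamma_1^2$. We argue by induction on $T$, for all $k$ at once. The case $T=0$ is trivial.

Suppose first that all the errors are at most $\ep_k$. Apart from at most $3d$ exceptions, the nonzero $\eta_t$ occur at times $t_l$ for which $t_{l+1}$ is defined. If there are such times, we sum \eqref{balance} and apply the induction hypothesis to the renormalized chain, which is shorter. Using $|\val_k|\le B_k$, \eqref{gain}, and $N_{k+1}^4\le2N_k^4$, we obtain
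\begin{equation}\label{good}
\Big|\sum_t\eta_t\Big|\le3d+2+\frac{C_1+C_2N_{k+1}^4\cE'}{B_k}\le C_1+\frac{C_2}2N_k^4\cE.
\end{equation}
If there are no such times, the last bound is immediate.

In general, the number $b$ of steps with $r_t>\ep_k$ is at most $\gamma_1^{-2}N_k^4\cE$. Removing them leaves at most $b+1$ chains, and \eqref{good} applies to each one. Therefore,
\[
\Big|\sum_t\eta_t\Big|\le b+(b+1)C_1+\frac{C_2}2N_k^4\cE\le C_1+C_2N_k^4\cE.\qedhere
\]
\end{proof}

A chain of level $k$ on $\Z$ has \emph{exact ends} if $x^t\in\Lambda_k$ and $r_t=0$ for all large $|t|$. For such $t$, we have $\pi_k(x^{t+1})=\pi_k(\tilde x^t)=\pi_k(x^t)+\eta_t$. Hence, the \emph{defect}
\[
\cD=\pi_k(x^{t''})-\pi_k(x^{t'})-\sum_{t'\le t<t''}\eta_t
\]
does not depend on $t'$ and $t''$ once $-t'$ and $t''$ are large.

\begin{proposition}\label{prop:defect}
There exists $C_3>0$ such that $|\cD|\le C_3N_k^4\cE$ for every chain of level $k$ with exact ends.
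\end{proposition}

\begin{proof}
Let $C_3=C_2+(4+C_1)/\gamma_1^2$, and call $|\cD|-C_3N_k^4\cE$ the excess of the chain. By \eqref{pi} and Lemma \ref{lem:flux}, the excess is at most $(4+C_1)(1-\cE/\ep_k^2)$.

Suppose that the excess is positive. Then, $\cE<\ep_k^2$, so Lemma \ref{lem:chain} applies. By \eqref{Lambda} and \eqref{gain}, the renormalized chain has exact ends. By \eqref{pi} and \eqref{balance}, its defect is $B_k\cD$, whereas $N_{k+1}^4\cE'\le B_kN_k^4\cE$. Thus, renormalization multiplies the excess by at least $B_k\ge2$. We can repeat this step indefinitely, which contradicts the upper bound $4+C_1$.
\end{proof}

\section{Proofs of Theorems \ref{thm:real} and \ref{thm:main}}\label{sec:proof}

Now, we suspend $f_1$. Let $\Lambda_Z\subset\Lambda_1$ correspond to the set $\Sigma_Z$ of Proposition \ref{prop:symb}. Because $n\ge d+1$, we can identify an open subset of $\T^n$ with $\T\times\R^d\times\R^{n-d-1}$, with coordinates $(\theta,x,y)$.

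Join $R$ to the identity in $SO(d)$, and join $G_1$ to $0$ linearly. This gives a smooth isotopy $\Phi_\theta$ of $\R^d$ with $\Phi_\theta=\mathrm{id}$ for $\theta\le1/2$ and $\Phi_\theta=f_1$ for $\theta\ge3/4$. The vector field
\[
X=\big(1,(\partial_\theta\Phi_\theta)\circ\Phi_\theta^{-1}(x),0\big),\qquad0\le\theta\le1,
\]
is smooth on $\T\times\R^{n-1}$. Its flow preserves the compact set
\[
\hat\Lambda=\{(\theta,\Phi_\theta(x),0)\,:\,0\le\theta\le1,\ x\in\Lambda_Z\}.
\]
We cut off $X$ outside a neighborhood of $\hat\Lambda$ and extend it by zero to $\T^n$. Extending $\pi_1$ as a constant along the orbits gives a continuous surjection $\pi:\hat\Lambda\to Z$.

Choose a smooth $V_0\ge0$ whose zero set is exactly $\hat\Lambda$. Choose also a smooth $\chi\ge0$, compactly supported in $\{0<\theta<1/2\}$, that equals $1$ near $\hat\Lambda\cap\{1/8\le\theta\le3/8\}$. Set
\[
V=V_0+\chi\,W_1(x_1)^2.
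\]
By Proposition \ref{prop:conj}, $V$ vanishes exactly on $\hat\Lambda$. The Hamiltonian \eqref{HXV} satisfies Assumptions \ref{A1}--\ref{A3}, and its Lagrangian is
\[
L=\tfrac12|q-X|^2+V\ge0.
\]
The orbits in $\hat\Lambda$ have zero action, so $c=0$.

\begin{lemma}\label{lem:action}
There exists $C>0$ such that every absolutely continuous curve $\gamma:[0,T]\to\T^n$ with endpoints in $\hat\Lambda$ satisfies
\[
|\pi(\gamma(T))-\pi(\gamma(0))|\le C\int_0^TL(\gamma,\dot\gamma)\,dt.
\]
\end{lemma}

\begin{proof}
Extend $\gamma$ to $\R$ by orbits of $X$. This does not change its action, $\cI$. Because $\pi$ is bounded, we may assume that $\cI$ is smaller than a fixed constant. Outside any neighborhood of $\hat\Lambda$, $L$ is bounded below by a positive multiple of $|q|$. Therefore, $\gamma$ stays in a small neighborhood of $\hat\Lambda$.

Write $\gamma=(\theta,x,y)$, and lift $\theta$ to $\R$. Since $\int|\dot\theta-1|^2\,dt\le C\cI$, the first times $t_j$ at which $\theta=j\in\Z$ satisfy $1/2\le t_{j+1}-t_j\le2$. Moreover, $|\theta(t)-j-(t-t_j)|\le1/16$ on $[t_j,t_{j+1}]$. Let $\cI_j$ be the action on this interval, and let $x^j=x(t_j)\in Q_2$.

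The function $\Phi_{\theta-j}^{-1}(x)$ is constant along $X$ for $-1/16\le\theta-j\le1$. Hence,
\[
\big|\Phi_{\theta(t)-j}^{-1}(x(t))-x^j\big|\le C\int_{t_j}^t|\dot\gamma-X(\gamma)|\,ds\le C\cI_j^{1/2}\qquad\text{on }[t_j,t_{j+1}].
\]
At $t=t_{j+1}$, this gives $|x^{j+1}-f_1(x^j)|^2\le C\cI_j$. For $3/16\le t-t_j\le5/16$, we have $\Phi_{\theta(t)-j}=\mathrm{id}$ and $\chi(\gamma(t))=1$. Thus, $W_1(x_1^j)^2\le2V(\gamma(t))+C\cI_j$ for these $t$, and integration yields $W_1(x_1^j)^2\le C\cI_j$.

Consequently, the pairs $(x^j,x^j)$ form a chain of level $1$ with exact ends and cost at most $C\cI$. Its defect is $\pi(\gamma(T))-\pi(\gamma(0))$. We conclude by Proposition \ref{prop:defect}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:real}]
The zero function is a subsolution. By the facts recalled in Section \ref{sec:bound}, $\cA\subset\{V=0\}=\hat\Lambda$, and the flow on $\cA$ is that of $X$. If $x\in\hat\Lambda$ is recurrent, there are arbitrarily long orbit segments that end at $x$ and start arbitrarily close to $x$. Closing them by straight segments of unit speed shows that $h(x,x)=0$. The recurrent points are dense by Proposition \ref{prop:symb}, so $\cA=\hat\Lambda$.

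Lemma \ref{lem:action} gives the inequality in \eqref{real}. In particular, $\delta(x,y)=0$ implies that $\pi(x)=\pi(y)$. Conversely, for $x\in\cA$, the function $\delta(x,\cdot)$ is continuous and constant along the orbits in $\cA$. By Proposition \ref{prop:symb}, it is a function of $\pi$. Thus, $\pi(x)=\pi(y)$ implies that $\delta(x,y)=\delta(x,x)=0$.

Finally, let $\psi$ have Lipschitz constant at most $1/C$, and set
\[
v=\inf_{x\in\cA}\big[\psi(\pi(x))+h(x,\cdot)\big].
\]
As an infimum of solutions of a convex first-order equation, $v$ belongs to $\cS$. By \eqref{real}, $v=\psi\circ\pi$ on $\cA$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Clearly, (ii) implies (i). Assume (i). Since $\lfloor n/2\rfloor\ge(n-1)/2$, Theorem \ref{thm:bound} shows that $\cQ(a,H)$ has zero $\lfloor n/2\rfloor$-dimensional Hausdorff measure. By Szpilrajn's theorem \cite[Chapter VII]{HW}, a separable metric space with zero $(j+1)$-dimensional Hausdorff measure has topological dimension at most $j$. Hence, $\dim Z\le\lfloor n/2\rfloor-1$, which is (iii).

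Assume (iii). If $\dim Z\ge1$, we apply Theorem \ref{thm:real} with $m=\dim Z$. By \eqref{real}, $\pi$ induces a continuous bijection from the compact space $\cQ(0,H)$ onto $Z$. This is a homeomorphism.

If $\dim Z=0$, embed $Z$ in a Cantor subset of $\T^n$. Take $X=0$ and a smooth $V\ge0$ that vanishes exactly on $Z$. Then, $\cA=Z$. Any two distinct points of $Z$ are separated by a partition of $Z$ into two compact sets. Every curve joining them crosses a region of fixed width where $V$ is bounded below, so their distance $\delta$ is positive. Thus, $\cQ(0,H)$ is homeomorphic to $Z$.
\end{proof}

\appendix

\section{Compositions of shears}\label{app}

Here, we prove Proposition \ref{prop:program}. We omit the index $k$, and \emph{bounded} means bounded by a constant that depends only on $d$. A \emph{shear controlled by $x_i$} is a map $x\mapsto x+\varphi(x_i)$ with $\varphi$ taking values in $\be_i^\perp$. Its inverse is the shear defined by $-\varphi$.

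We first work on $\Z^d$, with the norm $\|\al\|=|M\al|$, and we allow arbitrary functions $\varphi:\Z\to\Z^d\cap\be_i^\perp$. A permutation of $\Z^d$ is \emph{short} if it is a composition of a bounded number of shears with $\sup\|\varphi\|$ bounded. A \emph{product set} is a set of the form $\sX_1\times\dots\times\sX_d$. We write $\bn=(n_1,\dots,n_d)=(J,N,\dots,N)$.

\begin{lemma}\label{lem:swap}
Let $\sX$ and $\sX'$ be disjoint nonempty product sets in the ball $\|\al\|\le4d+2$. Suppose that $\vartheta(\al)=O\al+v$ maps $\sX$ onto $\sX'$, where $O$ is an even permutation of the last $d-1$ coordinates. Then, some short permutation equals $\vartheta$ on $\sX$, $\vartheta^{-1}$ on $\sX'$, and the identity on the rest of that ball.
\end{lemma}

\begin{proof}
Let $r$ be a bounded positive integer, and let $\sX$ be any product set in the ball $\|\al\|\le r$. We claim that a short permutation translates $\sX$ by $3r\bn$ and fixes the rest of this ball.

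Let $S_1$ add $3rn_2$ to $\al_2$ when $\al_1\in\sX_1$. For $2\le i\le d$, let $S_i$ add $3rn_{i+1}$ to $\al_{i+1}$ when $\al_i\in\sX_i+3rn_i$, where the index $d+1$ means $1$. Set $S=S_{d-1}\cdots S_1$. For $\al$ in the ball, $S_d$ moves $S\al$ if and only if $\al\in\sX$. Hence, $S^{-1}S_dS$ fixes the other points of the ball, and it translates $\sX$ by $3r(n_1\be_1+n_2\be_2)$. One more shear, active when $\al_1>rn_1$, adjusts the remaining coordinates. This proves the claim.

Because $O\in SL_{d-1}(\Z)$, $\vartheta$ is a composition of a bounded number of elementary linear shears in the last $d-1$ coordinates and two constant shears. Choose a bounded integer $r\ge4d+2$ such that all the intermediate images of $\sX$ lie in the ball of radius $r$. Apply the claim to $\sX$ with radius $r$, and then to $\sX'$ with radius $4r$. The resulting short permutation $\Gamma$ translates $\sX$ by $3r\bn$, translates $\sX'$ by $12r\bn$, and fixes the rest of the original ball.

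The balls of radius $r$ about $0$, $3r\bn$, and $12r\bn$ have disjoint projections on every axis. Thus, a shear can be applied to one of them without moving the other two. In this way, we apply $\vartheta$ in the second ball and $\vartheta^{-1}$ in the third one, in coordinates centered at these balls. Next, we exchange these two balls by translation. For this, a shear controlled by $\al_1$ moves the last $d-1$ coordinates, and a shear controlled by $\al_2$ moves the first one. Finally, we apply $\Gamma^{-1}$.
\end{proof}

\begin{lemma}\label{lem:tau}
Identify $(\al,\kappa)\in\sG\times(E\cup\{*\})$ with $\al+\kappa J\be_1\in\Z^d$. Then, $\tau$ is the restriction of a short permutation.
\end{lemma}

\begin{proof}
Write the cycle \eqref{R2} as a product of three transpositions of consecutive terms. Then, $\tau$ is a composition of $5d$ involutions. Each of them exchanges a set of triples with a disjoint set, by changing the flags in a fixed way and adding $0$, $1$, or $1-B$ to a fixed coordinate $b_i$.

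Split the first set according to the types of $b$ before and after the move. On each part, $b$ ranges over a product of integer intervals. Write $b_j=b_j'N^2+b_j''N+b_j'''$ with $0\le b_j'',b_j'''<N$. An interval of values of $b_j$ is a disjoint union of at most five product sets in $(b_j',b_j'',b_j''')$. When $1$ is added to $b_i$, we also split according to the three possible patterns of carries. This leaves a bounded number of pieces.

On each piece, \eqref{code} shows that the first coordinate depends only on the $b_j'$. The other coordinates are either zero or the digits $b_j'',b_j'''$ of the inner $b_j$. Hence, the piece is a product set in $\Z^d$. The move changes its first coordinate by a constant. If the set of inner coordinates does not change, the same is true of the other coordinates.

In the remaining cases, $b_i$ goes from $0$ to $1$ or from $B-2$ to $B-1$. Then, one of the $m$ pairs is constant on the piece: the last pair in the first case, and the pair of $b_i$ in the second. The move puts this pair in another position and gives it another constant value. Therefore, in all cases, the move has the form $O\al+v$, where $O$ permutes the $m$ pairs and so is even. We apply Lemma \ref{lem:swap} to each piece.
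\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:program}]
We realize the map in (ii) by smooth shears of $\R^d$, in four stages. Fix a smooth $\chi:\R\to[0,1]$, supported in $(-50,50)$ and equal to $1$ on $[-30,30]$. Let $y\in\Omega^\kappa$.

First, we map $j_\al(y)$ to $j_{\al+\kappa J\be_1}(y-\kappa\sigma\be_1)$. This is the translation by $\kappa(100-\sigma/J)\be_1$. Both before and after the translation, the first coordinates that correspond to different $\kappa$ lie in disjoint compact sets that do not depend on $k$. Thus, three shears suffice. The first one reads $\kappa$ from $x_1$ and adds $300\kappa$ to $x_2$. The second one reads $\kappa$ from $x_2$ and translates $x_1$. The third one reads $\kappa$ from $x_1$ and restores $x_2$. Their defining functions can be chosen smooth, bounded, independent of $k$, and locally constant near the relevant sets.

Second, we apply the shears of Lemma \ref{lem:tau}. We replace $\al\mapsto\al+\varphi(\al_i)$ with
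\[
x\mapsto x+100M\sum_{l\in\Z}\chi(n_ix_i-100l)\varphi(l).
\]
This shear sends $j_\al(y')$ to $j_{\al+\varphi(\al_i)}(y')$ for all $\al\in\Z^d$ and $y'\in Q_{30}$. After this stage, our point is $j_{\tilde\al+\tilde\kappa J\be_1}(y-\kappa\sigma\be_1)$.

Third, we apply the inverse of the first stage. Because $y+(\tilde\kappa-\kappa)\sigma\be_1\in\Omega^{\tilde\kappa}$, we reach $j_{\tilde\al}(y+(\tilde\kappa-\kappa)\sigma\be_1)$.

Fourth, we apply $R$ inside each box. Since $d$ is odd, $R$ is the composition of the quarter turns $(y_i,y_{i+1})\mapsto(y_{i+1},-y_i)$ for $i=1,\dots,d-1$. Each quarter turn consists of three elementary shears: add $y_{i+1}$ to $y_i$, subtract $y_i$ from $y_{i+1}$, and add $y_{i+1}$ to $y_i$. All the partial products and their inverses have norm at most $2$. The elementary shear $y\mapsto y\pm y_i\be_{i'}$ is realized simultaneously on all the boxes $j_\al(Q_{30})$ by
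\[
x\mapsto x\pm M\be_{i'}\sum_{l\in\Z}\chi(n_ix_i-100l)(n_ix_i-100l).
\]

Altogether, we have used a bounded number of shears with bounded defining functions. Because $J\le N$, these functions have $C^r$ norms at most $C_rN^r$. For some $\gamma_0>0$ independent of $k$, each shear is affine within distance $\gamma_0/N$ of each point at which it is used. After any number of them, the dependence on $y\in\Omega^\kappa$ is affine, with linear part $MU$. Here, $U$ is the identity or one of the partial products from the fourth stage.

Finally, a shear controlled by $x_i$ equals $R^{d-i}F_\psi R^{i-1}$ for some $\psi:\R\to\be_1^\perp$ with the same bounds. Since $R=F_0$, it is a composition of exactly $d$ maps of the required form. We begin the sequence with $d$ copies of $F_0$ and append further blocks of $d$ copies. Because $d$ is odd, we can reach a length $P>2d$ that depends only on $d$ and satisfies $P\equiv2\pmod4$. Then, $\Pi_c$ is $R^c$ composed with an initial segment of our shears, and (i)--(iii) follow.
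\end{proof}

\end{document}
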